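\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,enumitem,hyperref}
\setlist[enumerate,1]{label={\upshape(\roman*)},leftmargin=*}
\numberwithin{equation}{section}
\newtheorem{thmX}{Theorem}
\renewcommand{\thethmX}{\Alph{thmX}}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{exam}[equation]{Example}
\newtheorem{rem}[equation]{Remark}
\newcommand{\D}{\mathbf{D}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Kos}{Kos}
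\DeclareMathOperator{\Fib}{Fib}
\DeclareMathOperator{\Tot}{Tot}

\title{Nilpotence and finiteness in the cohomology of Artin stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the mod $\ell$ cohomology ring of a finitely presented Artin stack with separated diagonal, over an algebraically closed field, is finitely generated and satisfies Quillen's $F$-isomorphism theorem. We determine exactly how far the condition on the diagonal can be relaxed. This answers a question of Illusie and Zheng. We also show that Verdier duality preserves compact $\ell$-adic sheaves on every finitely presented Artin stack, proving a conjecture of Arinkin, Gaitsgory, Kazhdan, Raskin, Rozenblyum and Varshavsky.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

Let a compact Lie group $G$ act on a compact manifold $X$. Quillen \cite{Qu} proved that the ring $H^*_G(X,\F_\ell)$ is finitely generated, and that it is determined up to $F$-isomorphism by the elementary abelian $\ell$-subgroups of $G$ and their fixed loci. Illusie and Zheng \cite{IZ} carried both theorems over to the \'etale cohomology of global quotient stacks and of Deligne--Mumford stacks with finite inertia.

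This paper treats arbitrary Artin stacks. Fix an algebraically closed field $k$ and a prime $\ell$ invertible in $k$. By a \emph{stack} we mean an Artin $1$-stack of finite presentation over $k$. Its diagonal need not be separated and its stabilizers need not be affine. For a commutative ring $K$ in $D^b_c(Y,\F_\ell)$, restriction to the $\ell$-elementary points of $Y$ (see \S\ref{ssec:elem}) defines a ring homomorphism
\[
 \rho_{Y,K}: H^*(Y,K)\longrightarrow R^*(Y,K):=\varprojlim_{x:\mathcal S\to Y}H^*(\mathcal S,x^*K).
\]
Illusie and Zheng leave open whether $H^*(Y,K)$ is always finitely generated and whether $\rho_{Y,K}$ is always a uniform $F$-isomorphism, even when $Y$ is stratified by global quotients; see part (d) of the remark following \cite[Thm.~8.3]{IZ}.

There turns out to be exactly one obstruction. We say that $Y$ has \emph{$\ell$-separated diagonal} if, for every smooth connected curve $\Gamma$ over $k$ and every $y\in Y(\Gamma)$, an automorphism $\gamma$ of $y$ with $\gamma^\ell=1$ which is trivial over a dense open is trivial at every closed point. This is automatic when the diagonal is separated.

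\begin{thmX}\label{A}
For a stack $Y$, the following conditions are equivalent:
\begin{enumerate}
\item $Y$ has $\ell$-separated diagonal.
\item $H^*(Y,K)$ is a finitely generated $\F_\ell$-algebra for every commutative ring $K$ in $D^b_c(Y,\F_\ell)$.
\item $\rho_{Y,K}$ is a uniform $F$-isomorphism for every commutative ring $K$ in $D^b_c(Y,\F_\ell)$.
\end{enumerate}
When they hold, $H^*(Y,K)$ is a finite $H^*(Y,\F_\ell)$-module for every $K\in D^b_c(Y,\F_\ell)$. If moreover $Y$ is nonempty, the Krull dimension of $H^*(Y,\F_\ell)$ is the largest rank of an elementary abelian $\ell$-subgroup of a stabilizer.
\end{thmX}

Thus both questions have a positive answer for all stacks with separated diagonal. In general both have a negative answer, already for constant coefficients on a smooth Deligne--Mumford curve (Example~\ref{ex:nonsep}).

The proof passes through a second open problem. Let $\Shv(Y,\Lambda)$ be the $\infty$-category of ind-constructible sheaves of \cite[App.~F]{AGKRRV}. Its compact objects are constructible, but the converse fails: the constant sheaf on $B\mathbf G_m$ is not compact. One calls $Y$ \emph{Verdier-compatible} if Verdier duality preserves compact objects. In that case duality identifies $\Shv(Y,\Lambda)$ with its own dual category.

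\begin{thmX}\label{B}
Every stack is Verdier-compatible for coefficients in $\overline{\Q}_\ell$ or in a finite extension of $\Q_\ell$. A stack is Verdier-compatible for coefficients in $\F_\ell$ if and only if it has $\ell$-separated diagonal.
\end{thmX}

The first assertion proves \cite[Conj.~F.2.7]{AGKRRV} for $\ell$-adic sheaves, with no hypothesis on the diagonal. It was known for stacks that are Zariski-locally quotients \cite[Thm.~F.2.8]{AGKRRV}. The analogue for $D$-modules on QCA stacks in characteristic zero is due to Drinfeld and Gaitsgory \cite[Cor.~8.4.2]{DG}. The conjecture is taken up again in \cite{GRV}, where Verdier-compatibility is shown to be equivalent to a condition called tameness \cite[Prop.~4.6.4]{GRV}.

With $\Z_\ell$-coefficients, finite generation fails for some singular stacks with affine diagonal (Example~\ref{ex:node}). For smooth stacks we have the following.

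\begin{thmX}\label{C}
Let $Y$ be a smooth stack with affine stabilizers and $\ell$-separated diagonal. Then $H^*(Y,\Z_\ell)$ is a finitely generated $\Z_\ell$-algebra, and $H^*(Y,K)$ is a finite module over it for every $K\in D^b_c(Y,\Z_\ell)$.
\end{thmX}

The recent preprint \cite{FG} also studies finite generation for Artin stacks, working with $\Q_\ell$-coefficients. We have not been able to consult it in full, and we claim no priority for the rational statements in Remark~\ref{rem:rational} and Example~\ref{ex:node}.

All three theorems rest on the following nilpotence theorem. The important feature of part (i) is that the exponent does not depend on the coefficient ring.

\begin{thmX}\label{N}
Let $\Lambda$ be a finite quotient of the ring of integers of a finite extension of $\Q_\ell$. Let $Y$ be a stack with an atlas of dimension $\le d$, let $K$ and $C$ be constructible complexes of finite Tor-dimension on $Y$, and let $\varphi:\Lambda\to C$ be a morphism.
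\begin{enumerate}
\item Suppose $x^*(\varphi\otimes\id_K)=0$ for every representable $x:BP\to Y$ with $P$ a finite $\ell$-group. Then $\varphi^{\otimes(d+1)^2}\otimes\id_K=0$.
\item Let $\Lambda=\F_\ell$. Suppose that for every representable $x:BE\to Y$ with $E$ an elementary abelian $\ell$-group, $x^*(\varphi^{\otimes n}\otimes\id_K)=0$ for some $n$. Then $\varphi^{\otimes n}\otimes\id_K=0$ for some $n$.
\end{enumerate}
\end{thmX}

This is a statement about descendability in the sense of Mathew \cite{Ma}. Its proof uses the bookkeeping by which Khan proves descendability for surjections of algebraic spaces \cite[\S1]{Kh}: exponents of nilpotence add along a stratification and multiply along a descendable cover. The relation between nilpotence and $F$-isomorphism theorems goes back to Quillen and was developed by Mathew, Naumann and Noel \cite{MNN1,MNN2}.

The benefit of reducing to finite groups is that every map $BP\to Y$ extends to a smooth chart $[W/P]\to Y$, for elementary reasons (\S\ref{sec:charts}). In contrast with the local structure theorem of \cite{AHR}, this requires nothing of the stabilizers. On such charts, Theorem~\ref{B} comes down to the perfectness of the cohomology of a free action, as in \cite[Prop.~3.5]{DL}. For Theorem~\ref{A} we show that suitable powers of the Chern classes of regular representations descend from the charts to $Y$. They replace the Chern classes of a faithful vector bundle, which $Y$ need not possess.

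\section{Nilpotence}

\subsection{Definitions}

Let $\cO$ denote the ring of integers of a finite extension of $\Q_\ell$. The coefficient ring $\Lambda$ will be $\cO$, a finite quotient of $\cO$, the field $\cO[1/\ell]$, or $\overline\Q_\ell$. We write $\D(Y)=\D(Y,\Lambda)$ for the stable $\infty$-category of bounded constructible complexes of finite Tor-dimension, and we use the operations of \cite{LZ}. Tate twists are trivialized.

``Representable'' means representable by algebraic spaces. Direct images along representable morphisms preserve $\D$, and the groups of morphisms in $\D(Y)$ are finite $\Lambda$-modules; both facts follow from Deligne's finiteness theorem. An \emph{atlas} is a smooth surjection from an affine scheme of finite type.

\begin{defn}
Let $\varphi:\Lambda\to C$ be a morphism in $\D(Y)$, and write $\varphi^n$ for $\varphi^{\otimes n}$. We say that $\varphi$ \emph{kills} $K\in\D(Y)$ if $\varphi\otimes\id_K:K\to C\otimes K$ is zero. It is \emph{nilpotent on} $K$ if some $\varphi^n$ kills $K$.
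\end{defn}

For $q:Y'\to Y$ smooth and representable, $q^*$ has a left adjoint $q_\sharp$. It agrees locally on $Y'$ with a shift of $q_!$, so it satisfies base change and the projection formula. Put $M_q=q_\sharp\Lambda$ and define $\eta_q$ by the exact triangle
\[
 M_q\xrightarrow{\ \varepsilon\ }\Lambda\xrightarrow{\ \eta_q\ }C_q ,
\]
where $\varepsilon$ is the counit. By adjunction, a morphism $\varphi:\Lambda\to C$ factors through $\eta_q$ if and only if $q^*\varphi=0$. The stalks of $M_q$ compute the homology of the fibres, so $C_q$ lies in cohomological degrees $\le-1$ if $q$ is surjective.

Parts (iii) and (iv) below are variants of \cite[Lems.~1.23 and 1.8]{Kh}.

\begin{lem}\label{lem:formal}
Let $\varphi:\Lambda\to C$ be a morphism in $\D(Y)$.
\begin{enumerate}
\item The objects killed by $\varphi$ are closed under shifts, retracts and tensoring with any object. If $f:X\to Y$ is representable and $f^*\varphi$ kills $F$, then $\varphi$ kills $f_!F$. It also kills $f_*F$ if $C$ is dualizable.
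\item If $K'\to K\to K''$ is an exact triangle, $\varphi^m$ kills $K'$ and $\varphi^n$ kills $K''$, then $\varphi^{m+n}$ kills $K$.
\item If $\varphi^m$ kills $K$ over an open substack and $\varphi^n$ kills $K$ over its closed complement, then $\varphi^{m+n}$ kills $K$.
\item Let $q:Y'\to Y$ be smooth and representable. If $\eta_q^m$ kills $K$ and $q^*\varphi^n$ kills $q^*K$, then $\varphi^{mn}$ kills $K$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from the projection formulas. In (ii), the map $\varphi^m\otimes\id_K$ vanishes on $K'$, so it factors through some $\psi:K''\to C^{\otimes m}\otimes K$. We have $(\varphi^n\otimes\id)\circ\psi=(\id\otimes\psi)\circ(\varphi^n\otimes\id_{K''})=0$. For (iii), apply (i) and (ii) to $j_!j^*K\to K\to i_*i^*K$.

In (iv), $K$ is a retract of $\Fib(\eta_q^m)\otimes K$. This object has a filtration with the $m$ graded pieces
\begin{equation}\label{eq:pieces}
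 M_q\otimes C_q^{\otimes i}\otimes K\simeq q_\sharp q^*(C_q^{\otimes i}\otimes K),\qquad 0\le i<m.
\end{equation}
Each is killed by $\varphi^n$, and we conclude by (ii).
\end{proof}

\begin{lem}\label{lem:affine}
Let $S$ be an affine scheme of finite type and dimension $\le d$. If $C\in\D(S)$ lies in degrees $\le-1$, then $\varphi^{d+1}=0$ for every $\varphi:\Lambda\to C$.
\end{lem}

\begin{proof}
The complex $C^{\otimes(d+1)}$ lies in degrees $\le-d-1$. Hence $H^0(S,C^{\otimes(d+1)})=0$ by Artin's vanishing theorem.
\end{proof}

\subsection{Compact objects}

The category $\Shv(Y,\Lambda)$ is compactly generated by the objects $g_!F$, where $g:S\to Y$ is a morphism from an affine scheme of finite type and $F\in\D(S)$ \cite[App.~F.1]{AGKRRV}. Accordingly, for any $\Lambda$, we call $K\in\D(Y)$ \emph{compact} if it lies in the thick subcategory generated by these objects. Only this description will be used.

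\begin{lem}\label{lem:compact}
Let $p:U\to Y$ be an atlas. For $K\in\D(Y)$ the following conditions are equivalent:
\begin{enumerate}
\item $K$ is compact.
\item Every $\varphi:\Lambda\to C$ with $C$ in degrees $\le-1$ is nilpotent on $K$.
\item $\eta_p$ is nilpotent on $K$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemmas~\ref{lem:formal} and \ref{lem:affine}, the objects on which such a $\varphi$ is nilpotent form a thick subcategory containing every $g_!F$. So (i) implies (ii), which clearly implies (iii). Finally, (iii) implies (i) because the objects \eqref{eq:pieces} are compact for $q=p$.
\end{proof}

It follows that the compact objects form a tensor ideal, and that compactness can be checked on the strata of a finite stratification. In particular every object on an algebraic space is compact. By base change for $g_!$, pullback along a representable morphism therefore preserves compact objects.

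We regard a class in $H^{2n}(Y,\Lambda)$ as a morphism $\Lambda\to\Lambda[2n]$.

\begin{lem}\label{lem:chern}
Let $V$ be a vector bundle of rank $n$ on $Y$ whose frame bundle is an algebraic space. If $c_1(V),\dots,c_n(V)$ are nilpotent on $K$, then $K$ is compact.
\end{lem}

\begin{proof}
Let $Y_j\to Y$ be the bundle of $j$-tuples of linearly independent vectors of $V$. The pullback of $K$ to the algebraic space $Y_n$ is compact. The projection $q:Y_{j+1}\to Y_j$ is the complement in $V$ of a trivial subbundle of rank $j$. By the Gysin triangle, $\eta_q$ is identified with the top Chern class of the quotient bundle, which is $c_{n-j}(V)$. By Lemmas~\ref{lem:formal}(iv) and \ref{lem:compact}, compactness of $K$ on $Y_{j+1}$ thus implies compactness on $Y_j$.
\end{proof}

\subsection{Classifying stacks}

The next statement combines the transfer of Becker and Gottlieb \cite{BG} with the replacement of a commutative group by its $\ell$-power torsion, a device which \cite{IZ} attribute to Deligne.

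\begin{prop}\label{prop:sylow}
Let $\Lambda$ be finite, and let $G$ be a smooth algebraic group over an algebraically closed extension $\Omega$ of $k$. There is a finite $\ell$-subgroup $P\subseteq G(\Omega)$ such that $\eta_q=0$ for $q:BP\to BG$.
\end{prop}

\begin{proof}
Call a smooth closed subgroup $H\subseteq G$ \emph{large} if $\varepsilon:M_q\to\Lambda$ has a section for $q:BH\to BG$. A large subgroup of a large subgroup is large.

\emph{Step 1. If $\chi(G/H)$ is prime to $\ell$, then $H$ is large.}
The object $M=M_q$ is dualizable, because its pullback to the atlas $\Spec\Omega$ is. The diagonal of $q$ induces $\Delta:M\to M\otimes M$ with $(\id\otimes\varepsilon)\circ\Delta=\id$. Consider
\[
 \tau:\Lambda\xrightarrow{\mathrm{coev}}M^\vee\otimes M\xrightarrow{\id\otimes\Delta}M^\vee\otimes M\otimes M\xrightarrow{\mathrm{ev}\otimes\id}M.
\]
Then $\varepsilon\tau\in H^0(BG,\Lambda)=\Lambda$ is the trace of $\id_M$. On the stalk this is $\chi(G/H)$, which is a unit.

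\emph{Step 2. There is a large subgroup $H$ with $H^0$ commutative and $\pi_0H$ an $\ell$-group.}
By the theorems of Chevalley and Rosenlicht (see \cite{Br}), $G^0=L\cdot Z$. Here $L$ is the largest smooth connected affine subgroup, $Z$ is smooth, connected and central in $G^0$, and both are normal in $G$. Let $T$ be a maximal torus of $L$ and $N$ its normalizer in $G$. Then $G/N$ is the variety of maximal tori of $L$. It has Euler characteristic $1$, since the Weyl group acts on $H^*(L/T,\Q_\ell)$ by the regular representation. So $N$ is large.

The subgroup $A=T\cdot Z$ is connected, commutative and normal in $N$. The centralizer of $T$ in $L$ is the product of $T$ and a connected unipotent group, so $N^0/A$ is connected unipotent. The successive quotients of its derived series have uniquely $\ell$-divisible groups of $\Omega$-points. Hence a Sylow $\ell$-subgroup $Q\subseteq\pi_0N$ lifts to $N/A$. Let $H\subseteq N$ be the preimage of a lift. Then $N/H$ is a disjoint union of $[\pi_0N:Q]$ affine spaces, so $H$ is large by Step 1.

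\emph{Step 3. The group $H$ has a large finite $\ell$-subgroup.}
Let $|Q|=\ell^s$. The class of $H$ in $H^2(Q,A(\Omega))$ is annihilated by $\ell^s$, and $A(\Omega)$ is $\ell$-divisible, so the class comes from $H^2(Q,A[\ell^s])$. This gives a subgroup $P_s\subseteq H(\Omega)$ which is an extension of $Q$ by $A[\ell^s]$. For $n\ge s$ put $P_n=A[\ell^n]\cdot P_s$, and let $\eta_n:\Lambda\to C_n$ be the morphism attached to $BP_n\to BH$.

We have $H/P_n=A/A[\ell^n]\simeq A$, and the projection $H/P_n\to H/P_{n+r}$ becomes multiplication by $\ell^r$. The cohomology of $A$ is an exterior algebra on $H^1$ and vanishes above degree $e=2\dim A$. Choose $r$ with $\ell^r\Lambda=0$. Then $C_n\to C_{n+r}$ is zero on cohomology sheaves, and all the $C_n$ lie in the same $e$ consecutive degrees. A composite of $e$ such maps is zero. As $\eta_{s+er}$ factors through $C_s\to C_{s+er}$, the subgroup $P_{s+er}$ is large.
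\end{proof}

\subsection{Proof of Theorem~\ref{N}}

Both parts follow from the next statement.

\begin{prop}\label{prop:test}
In the situation of Theorem~\ref{N}, there are finitely many representable morphisms $x_i:BP_i\to Y$, with $P_i$ finite $\ell$-groups, such that the following holds for every $n$. If $x_i^*\varphi^n$ kills $x_i^*K$ for all $i$, then $\varphi^{(d+1)^2n}$ kills $K$.
\end{prop}

\begin{proof}
By topological invariance we may assume $Y$ reduced. The complement of a dense open substack has an atlas of dimension $\le d-1$, and $(d+1)+d^2\le(d+1)^2$. By Lemma~\ref{lem:formal}(iii) and induction on $d$, it suffices to find finitely many $x_i$ and a dense open on which the conclusion holds with exponent $(d+1)n$.

After shrinking, $Y$ is a gerbe over an affine scheme $S$ of dimension $\le d$ \cite[Tag~06RC]{St}. Treating components separately, we may assume $S$ integral. Let $\Omega$ be an algebraic closure of $k(S)$. The fibre of $Y$ over $\Spec\Omega$ is $BG$ for an algebraic group $G$, and pullback along $BG_{\mathrm{red}}\to BG$ is an equivalence by topological invariance. Choose $P\subseteq G_{\mathrm{red}}(\Omega)$ as in Proposition~\ref{prop:sylow}.

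The morphism $\Spec\Omega\times BP\to Y$ spreads out to $X\times BP\to Y$, where $X$ is the spectrum of a finitely generated $k$-subalgebra of $\Omega$. Shrink $X$ so that this morphism is representable and the pullbacks of $K$ and $C$ are lisse. Let $x:BP\to Y$ be its restriction to a closed point of $X$. If $x^*\varphi$ is not nilpotent on $x^*K$, there is nothing to prove. Otherwise it is enough to treat the least $n$ for which $x^*\varphi^n$ kills $x^*K$.

Let $\pi:X\times BP\to X$ be the projection. The functor $R\pi_*$ is group cohomology. Hence $R^0\pi_*(K^\vee\otimes C^{\otimes n}\otimes K)$ is locally constant, and its formation commutes with base change. Its section $\varphi^n\otimes\id_K$ vanishes at one point, so it vanishes at $\Spec\Omega$. Thus $\varphi^n$ kills $K$ on $\Spec\Omega\times BP$. By the choice of $P$ and Lemma~\ref{lem:formal}(iv), it kills $K$ on $BG$.

Since $\Lambda$ is finite, continuity of \'etale cohomology gives a nonempty \'etale $S$-scheme $S'$ of finite type such that $\varphi^n$ kills $K$ on $Y\times_SS'$. Shrink $S$, keeping it affine, so that $q:S'\to S$ is surjective. Then $\eta_q^{d+1}=0$ by Lemma~\ref{lem:affine}, and the same holds after base change to $Y$. By Lemma~\ref{lem:formal}(iv), $\varphi^{(d+1)n}$ kills $K$.
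\end{proof}

\begin{proof}[Proof of Theorem~\ref{N}]
Part (i) is the case $n=1$. For (ii) we use Carlson's theorem \cite[Thm.~2.1]{Ca}: for a finite group $P$, the trivial $\F_\ell[P]$-module is a direct summand of a finite module with a filtration whose graded pieces are induced from elementary abelian $\ell$-subgroups. So for representable $x:BP\to Y$, the object $x^*K$ lies in the thick subcategory generated by objects $f_!(F\otimes f^*x^*K)$, where $f:BE\to BP$ comes from such a subgroup. By Lemma~\ref{lem:formal}, $x^*\varphi$ is nilpotent on $x^*K$. Now apply Proposition~\ref{prop:test}.
\end{proof}

\section{Equivariant charts}\label{sec:charts}

Fix a stack $Y$ and an atlas $p:U\to Y$ of relative dimension $\le\delta$. Throughout this section $P$ is a finite $\ell$-group.

\subsection{Existence}

\begin{lem}\label{lem:chart}
There are a quasi-affine $P$-scheme $W$ of finite type and a smooth morphism $b:[W/P]\to Y$ with the following property. For every algebraically closed extension $\Omega$ of $k$, every $x:\Spec\Omega\times BP\to Y$ is isomorphic to the restriction of $b$ to a fixed point $w\in W^P(\Omega)$.
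\end{lem}

\begin{proof}
Let $X$ be the fibre product over $Y$ of copies of $U$ indexed by $P$. It is an algebraic space on which $P$ acts by permuting the factors. A $T$-point of $[X/P]$ consists of an object $y\in Y(T)$, a $P$-torsor $T'\to T$, and a lift of $y|_{T'}$ to $U$. The projection $[X/P]\to Y$ is smooth.

Given $x$, take the tautological torsor $\Spec\Omega\to\Spec\Omega\times BP$ and any lift of $\Spec\Omega\to Y$ to $U$. This lifts $x$ to a morphism $\Spec\Omega\times BP\to[X/P]$ over $BP$, which is the same as a fixed point $v\in X(\Omega)$.

Choose an \'etale surjection $e:X'\to X$ with $X'$ affine, and put
\[
 W=\{(v,(w_\gamma)_{\gamma\in P})\in X\times X'^{\,|P|}:\ \gamma\, e(w_\gamma)=v\text{ for all }\gamma\}.
\]
Let $h\in P$ send $(v,(w_\gamma))$ to $(hv,(w_{h^{-1}\gamma}))$. Then $W\to X$ is \'etale and equivariant, and a fixed point of $X(\Omega)$ lifts to a fixed point with all $w_\gamma$ equal. The map $W\to X'^{\,|P|}$ is a monomorphism of finite type, so $W$ is quasi-affine.
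\end{proof}

The dimension of this chart grows with $P$. It can be cut down near a given fixed point.

\begin{lem}\label{lem:slice}
In Lemma~\ref{lem:chart}, every $w\in W^P(k)$ lies on a $P$-stable locally closed subscheme $W'\subseteq W$ which is smooth over $Y$ of relative dimension $\le\delta$.
\end{lem}

\begin{proof}
Intersecting the translates of an affine neighbourhood of $w$, we may assume $W$ affine. Let $y\in Y(k)$ be the image of $w$, and let $\Phi=W\times_{Y,y}\Spec k$, a smooth algebraic space. We have $[W/P]\times_{Y\times BP}[w/P]=[\Phi/P]$ for an action of $P$ on $\Phi$. This action makes $\Phi\to W$ equivariant and fixes the point $\tilde w=(w,\id)$.

The fibre of $\Phi\to W$ over $w$ is the group scheme $\Aut(y)$. So the kernel of $T_{\tilde w}\Phi\to T_wW$ is its Lie algebra. This has dimension $\le\delta$, since $\Aut(y)$ also embeds in the smooth space $U\times_{Y,y}\Spec k$.

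As $|P|$ is invertible in $k$, we can choose a $P$-stable complement to the kernel of $T_w^*W\to T^*_{\tilde w}\Phi$ and lift it equivariantly to a space of functions vanishing at $w$. Let $W'$ be their zero scheme. A basis of this space restricts to functions on $\Phi$ with linearly independent differentials at $\tilde w$. Hence $W'\to Y$ is smooth at $w$, of relative dimension $\dim\ker(T_{\tilde w}\Phi\to T_wW)\le\delta$. Finally, replace $W'$ by the $P$-stable open where it is smooth over $Y$ of relative dimension $\le\delta$.
\end{proof}

\subsection{Stabilizers}

Let $W$ be a separated $P$-scheme of finite type and $b:[W/P]\to Y$ a morphism. For $w\in W$, let $N_w\subseteq P$ be the kernel of the map induced by $b$ on the stabilizer of a geometric point over $w$. Then $b$ is representable if and only if every $N_w$ is trivial.

\begin{lem}\label{lem:kernel}
There is an integer $\nu\ge1$, depending only on $Y$, with the following property. For all $P$, $W$ and $b$ as above, the set of $w$ with $N_w=1$ is contained in a $P$-stable open $W^\circ\subseteq W$ on which $|N_w|\le\nu$. If $Y$ has $\ell$-separated diagonal, we may take $\nu=1$.
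\end{lem}

\begin{proof}
Let $I\to U$ be the pullback of the inertia stack. Choose an \'etale surjection $J\to I$ with $J$ affine. Let $\nu$ be a bound for the cardinalities of its geometric fibres, or $\nu=1$ in the $\ell$-separated case.

For a subgroup $Q\subseteq P$, the set $Z_Q=\{w: Q\subseteq N_w\}$ is a constructible subset of the closed subscheme $W^Q$. Let $W^\circ$ be the complement of the closures of the $Z_Q$ with $|Q|>\nu$. Suppose the constructible set $\{w:N_w=1\}\smallsetminus W^\circ$ is nonempty. Then it contains a closed point $w$, lying in $\overline{Z_Q}\smallsetminus Z_Q$ for some $Q$ with $|Q|>\nu$.

Choose a smooth connected curve $\Gamma\to W^Q$ which sends a closed point $0$ to $w$ and the generic point into $Z_Q$. We obtain $y\in Y(\Gamma)$ and a homomorphism $Q\to\Aut(y)$ which is injective at $0$ and trivial over a dense open. In the $\ell$-separated case this is impossible, since $Q$ has an element of order $\ell$.

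In general, let $V$ be the strict henselization of $\Gamma$ at $0$, and lift $y$ to $u\in U(V)$. The elements of $Q$ give distinct points of $I(V)$, which lift to distinct points of $J(V)$. These remain distinct over the fraction field of $V$, because $J$ is separated. There they all lie over the single point $(u,1)$ of $I$. So $|Q|\le\nu$, a contradiction.
\end{proof}

\section{Verdier duality}

\subsection{Direct images}

We keep $p$, $\delta$ and $\nu$ from \S\ref{sec:charts}, and put $\mu=\nu!$.

\begin{prop}\label{prop:main}
Let $g:S\to Y$ be a morphism from an affine scheme of finite type. Put $n=(\dim S+\delta+1)^2$ and $N=(\dim U+1)^2n$. Then $(\mu\eta_p)^N$ kills $g_*F$ for every coefficient ring $\Lambda$ and every $F\in\D(S,\Lambda)$.
\end{prop}

\begin{proof}
Suppose first that $\Lambda$ is finite. By Theorem~\ref{N}(i), it suffices to show that $x^*(\mu\eta_p)^n$ kills $x^*g_*F$ for each representable $x:BP\to Y$ with $P$ a finite $\ell$-group. Let $\theta:\Lambda\to C$ be the morphism attached to the atlas $\Spec k\to BP$. Its target is dualizable. Since $x^*\eta_p$ vanishes on $\Spec k$, it factors through $\theta$. So it is enough to show that $(\mu\theta)^n$ kills $x^*g_*F$.

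By Lemmas~\ref{lem:chart}, \ref{lem:slice} and \ref{lem:kernel}, $x$ is the restriction to a fixed point of a smooth morphism $b:[W/P]\to Y$ such that $W\to Y$ has relative dimension $\le\delta$ and all $N_w$ have order $\le\nu$. Put $\Sigma=[W/P]\times_YS$, with projection $g':\Sigma\to[W/P]$. We also write $\theta$ for its pullbacks to $[W/P]$ and to $\Sigma$.

The stack $\Sigma$ has an \'etale cover by the algebraic space $W\times_YS$, which has dimension $\le\dim S+\delta$. Its stabilizers are among the groups $N_w$. So if $Q$ is a finite $\ell$-group and $BQ\to\Sigma$ is representable, then $|Q|$ divides $\mu$. The pullback of $\theta$ to $BQ$ vanishes on $\Spec k$, so it is annihilated by $|Q|$, by the usual transfer argument. Theorem~\ref{N}(i), applied to $\Sigma$, now gives $(\mu\theta)^n=0$ on $\Sigma$.

By Lemma~\ref{lem:formal}(i), $(\mu\theta)^n$ kills $g'_*(F|_\Sigma)$. This object is $b^*g_*F$ by smooth base change. Restricting to the fixed point proves the claim.

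Next let $\Lambda=\cO$. The functor $g_*$ commutes with reduction modulo $\ell^r$, and $\mu$ and $N$ do not depend on $r$. Hence
\[
 (\mu\eta_p)^N\otimes\id\in\Hom(g_*F,\;C_p^{\otimes N}\otimes g_*F)
\]
is divisible by $\ell^r$ for all $r$. It vanishes because this group is a finite $\cO$-module. The remaining cases follow by extension of scalars, since on the scheme $S$ the complex $F$ has a model over some $\cO$.
\end{proof}

\begin{cor}\label{cor:verdier}
Suppose that $\ell$ is invertible in $\Lambda$, or that $Y$ has $\ell$-separated diagonal. Then:
\begin{enumerate}
\item Verdier duality preserves the compact objects of $\D(Y)$.
\item $H^*(Y,K)$ is a finite $\Lambda$-module for every compact $K$.
\item $f_*$ preserves compact objects for every representable $f:X\to Y$.
\end{enumerate}
\end{cor}

\begin{proof}
In either case $\mu$ is a unit of $\Lambda$. So $g_*F$ is compact by Proposition~\ref{prop:main} and Lemma~\ref{lem:compact}. Duality exchanges $g_!$ and $g_*$, which gives (i). Since duality is an involution, the compact objects are then also generated as a thick subcategory by the objects $g_*F$. Now (ii) follows from $H^*(Y,g_*F)=H^*(S,F)$.

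A representable morphism is injective on automorphism groups, so in (iii) the stack $X$ satisfies the same hypothesis as $Y$. The assertion follows from $f_*g_*=(fg)_*$.
\end{proof}

\subsection{Proof of Theorem~\ref{B}}

The following lemma supplies the converse implications in both Theorem~\ref{A} and Theorem~\ref{B}.

\begin{lem}\label{lem:bad}
Let $\Lambda=\F_\ell$ and $E=\Z/\ell$, and suppose the diagonal of $Y$ is not $\ell$-separated. Then there are a smooth affine curve $S$, a morphism $g:S\to Y$ and a representable $x:BE\to Y$ such that the unit $\Lambda\to x^*g_*\Lambda$ has a retraction.
\end{lem}

\begin{proof}
Choose $\Gamma$, $y$ and $\gamma$ violating the definition. After shrinking, $\Gamma$ is affine and $\gamma$ is nontrivial at a closed point $0$ and trivial on $S=\Gamma\smallsetminus\{0\}$. These data define $h:\Gamma\times BE\to Y$. Its restriction $x$ to $\{0\}\times BE$ is representable, and its restriction to $S\times BE$ factors through $g=y|_S$.

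Let $j:S\to\Gamma$ be the inclusion. We obtain a base change map $h^*g_*\Lambda\to(j\times\id)_*\Lambda$ compatible with units. On $\{0\}\times BE$ its target is the constant complex $\Lambda\oplus\Lambda[-1]$. Projection to the first summand gives the retraction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
The positive assertions are Corollary~\ref{cor:verdier}(i). Suppose the diagonal is not $\ell$-separated, and take $g$ and $x$ as in Lemma~\ref{lem:bad}. A generator of $H^2(BE,\F_\ell)$ is not nilpotent, so $\F_\ell$ is not compact on $BE$ by Lemma~\ref{lem:compact}. Hence $g_*\F_\ell$ is not compact. But it is the Verdier dual of the compact object $g_!\F_\ell[2]$.
\end{proof}

\subsection{A criterion for finite generation}

For $z\in H^{2n}(Y,\Lambda)$ with $n>0$, let $\Lambda/z$ be the cofibre of $z:\Lambda\to\Lambda[2n]$. Its defining triangle shows that it is killed by $z^2$. For a finite sequence $\mathbf z=(z_1,\dots,z_s)$ of such classes, put
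\[
 \Kos(\mathbf z)=\Lambda/z_1\otimes\dots\otimes\Lambda/z_s .
\]
This object is dualizable and is killed by every $z_i^2$.

\begin{prop}\label{prop:koszul}
Under the hypothesis of Corollary~\ref{cor:verdier}, suppose that $\Kos(\mathbf z)$ is compact. Then $H^*(Y,K)$ is a finite $\Lambda[z_1,\dots,z_s]$-module for every $K\in\D(Y)$.
\end{prop}

\begin{proof}
Put $H_i=H^*(Y,K\otimes\Lambda/z_1\otimes\dots\otimes\Lambda/z_i)$. The object $K\otimes\Kos(\mathbf z)$ is compact, so $H_s$ is finite over $\Lambda$ by Corollary~\ref{cor:verdier}(ii). Up to a shift, $H_{i-1}/z_iH_{i-1}$ is a submodule of $H_i$. Moreover $H_{i-1}$ is bounded below and $z_i$ has positive degree. So if $H_i$ is finite over $\Lambda[z_1,\dots,z_s]$, then so is $H_{i-1}$, by the graded Nakayama lemma.
\end{proof}

\section{Mod $\ell$ cohomology}

In this section $\Lambda=\F_\ell$, and $E$ always denotes an elementary abelian $\ell$-group. A \emph{commutative ring} on $Y$ is a commutative monoid in the homotopy category of $\D(Y)$.

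\subsection{Elementary points}\label{ssec:elem}

Following \cite[\S8]{IZ}, an \emph{$\ell$-elementary point} of $Y$ is a representable morphism $x:\mathcal S=[S/E]\to Y$, where $S$ is a strictly local scheme on which $E$ acts, trivially on the closed point. Morphisms between such points are morphisms over $Y$. The graded ring $R^*(Y,K)$ is the degreewise limit of the rings $H^*(\mathcal S,x^*K)$. It is contravariant for representable morphisms. If $\Omega$ is an algebraic closure of the residue field of $S$, the Hochschild--Serre spectral sequence gives
\begin{equation}\label{eq:closedpt}
 H^*(\mathcal S,x^*K)\simeq H^*(\Spec\Omega\times BE,x^*K).
\end{equation}

A homomorphism of graded-commutative $\F_\ell$-algebras is a \emph{uniform $F$-isomorphism} if there is an $e$ such that $u^{\ell^e}=0$ for every homogeneous $u$ in the kernel, and $u^{\ell^e}$ lies in the image for every homogeneous $u$ in the target. We will use the following case of \cite[Thm.~8.3]{IZ}: \emph{if $Y$ is a Deligne--Mumford stack with finite inertia, then $\rho_{Y,K}$ is a uniform $F$-isomorphism for every commutative ring $K$.}

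For any stack $Y$, the elementary abelian $\ell$-subgroups of the geometric stabilizers have bounded rank. Indeed, the stabilizers are the fibres of a morphism of finite presentation, so their dimensions and numbers of components are bounded. The maximal rank is subadditive in extensions. It is zero for connected unipotent groups and is twice the dimension for abelian varieties, and there are finitely many root data of a given dimension. We write $r$ for the largest rank that occurs. By spreading out, it occurs at a $k$-point.

\subsection{Descent of powers}

The next lemma is the standard argument for $F$-surjectivity; compare \cite{Qu,MNN2}.

\begin{lem}\label{lem:powers}
Let $q:Y_0\to Y$ be smooth and representable with $\eta_q^N=0$, and let $Y_\bullet$ be its \v Cech nerve. Let $K$ be a commutative ring on $Y$. If $v\in H^{2n}(Y_0,K)$ has equal pullbacks to $Y_1$, then $v^{\ell^{2N}}$ lies in the image of $H^*(Y,K)$.
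\end{lem}

\begin{proof}
Put $M_s=\Fib(\eta_q^s)$, so that $M_1=M_q$. By \cite[Prop.~2.14]{MNN1}, applied in the opposite category, $M_1\to M_2\to\cdots$ is the sequence of partial realizations of the simplicial object $M_q^{\otimes\bullet+1}$. Therefore
\[
 \Tot_{\le s-1}R\Gamma(Y_\bullet,K)\simeq R\Hom(M_s,K).
\]
The spectral sequence of this tower has $E_1^{i,j}=H^j(Y_i,K)$. It is multiplicative, and graded-commutative from $E_2$ onwards. By assumption $v\in E_2^{0,2n}$. The Leibniz rule shows inductively that $v^{\ell^j}$ survives to $E_{j+2}$. So $v'=v^{\ell^{2N}}$, viewed as a morphism out of $M_1$, extends to a morphism $\tilde v$ out of $M_{2N}$.

Since $\eta_q^N=0$, the map $M_N\to\Lambda$ has a section $\sigma$. Let $\iota:M_1\to M_N$ and $\kappa:M_N\to M_{2N}$ be the transition maps. The difference $\iota-\sigma\varepsilon$ factors through $C_q^{\otimes N}[-1]\to M_N$. The composite of the latter map with $\kappa$ factors through $\id\otimes\eta_q^N:C_q^{\otimes N}[-1]\to C_q^{\otimes2N}[-1]$, which is zero. Hence $\kappa\iota=\kappa\sigma\varepsilon$. This says that $\tilde v\kappa\sigma\in H^*(Y,K)$ pulls back to $v'$.
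\end{proof}

\begin{prop}\label{prop:cover}
Suppose $Y$ has $\ell$-separated diagonal. There is a smooth representable morphism
\[
 q:Y_0=\coprod_{s=0}^r\,[W_s/(\Z/\ell)^s]\longrightarrow Y,
\]
with each $W_s$ quasi-affine of finite type, such that:
\begin{enumerate}
\item every representable $\Spec\Omega\times BE\to Y$, with $\Omega$ algebraically closed, lifts to $Y_0$;
\item $\eta_q^N=0$ for some $N$.
\end{enumerate}
\end{prop}

\begin{proof}
Take the chart of Lemma~\ref{lem:chart} for $P=(\Z/\ell)^s$. Let $W_s$ be the open subscheme given by Lemma~\ref{lem:kernel} with $\nu=1$. Then $q$ is representable and satisfies (i). It follows that $\eta_q$ vanishes on every representable $BE\to Y$, and Theorem~\ref{N}(ii) gives (ii).
\end{proof}

\subsection{Proof of Theorem~\ref{A}}

We first assume that $Y$ is nonempty with $\ell$-separated diagonal. Fix $q:Y_0\to Y$ as in Proposition~\ref{prop:cover}, and put $Y_1=Y_0\times_YY_0$.

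\emph{Finite generation.}
For $E$ of rank $\le r$, let $V_E$ be the free $k[E]$-module of dimension $\ell^r$ over $k$. Its restriction along any injection $E'\to E$ is isomorphic to $V_{E'}$. Let $V$ be the vector bundle on $Y_0$ attached to the representations $V_{(\Z/\ell)^s}$. For every representable $BE\to Y_0$, the induced homomorphism $E\to(\Z/\ell)^s$ is injective, so $V$ pulls back to $V_E$.

The projections $Y_1\to Y_0$ are representable. So the two pullbacks of $c_i(V)$ to $Y_1$ agree on every representable $BE\to Y_1$. By Theorem~\ref{N}(ii) their difference is nilpotent, and hence their $\ell^j$-th powers agree for large $j$. Lemma~\ref{lem:powers} now gives an integer $e$ and classes
\[
 z_i\in H^*(Y,\F_\ell)\quad\text{with}\quad q^*z_i=c_i(V)^{\ell^e},\qquad 1\le i\le\ell^r.
\]
By Proposition~\ref{prop:cover}(i), every representable $x:BE\to Y$ satisfies
\begin{equation}\label{eq:dickson}
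 x^*z_i=c_i(V_E)^{\ell^e}.
\end{equation}

Thus the Chern classes of the faithful representation $V_E$ are nilpotent on $x^*\Kos(\mathbf z)$. By Lemma~\ref{lem:chern} this object is compact, so $x^*\eta_p$ is nilpotent on it for an atlas $p$ of $Y$. By Theorem~\ref{N}(ii) and Lemma~\ref{lem:compact}, $\Kos(\mathbf z)$ is compact. Proposition~\ref{prop:koszul} shows that $H^*(Y,K)$ is finite over $\F_\ell[\mathbf z]$ for every $K\in\D(Y)$. This proves (ii) and the assertion about modules.

\emph{Krull dimension.}
Choose a representable $x:BE\to Y$ with $E$ of rank $r$. Every elementary abelian $\ell$-subgroup of a stabilizer embeds abstractly in $E$. So by \eqref{eq:dickson} and Theorem~\ref{N}(ii), a homogeneous polynomial in the $z_i$ which vanishes under $x^*$ is nilpotent. Both $H^*(Y,\F_\ell)$ and $H^*(BE,\F_\ell)=H^*(Y,x_*\F_\ell)$ are finite over $\F_\ell[\mathbf z]$. They therefore have the same Krull dimension, namely $r$.

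\emph{The $F$-isomorphism.}
Let $K$ be a commutative ring. If $u:\F_\ell\to K[n]$ lies in the kernel of $\rho_{Y,K}$, then a tensor power of $u$ vanishes by Theorem~\ref{N}(ii), so $u$ is nilpotent in $H^*(Y,K)$. This ring is finitely generated, so the kernel is a nilpotent ideal. The same holds for $Y_1$, which has $\ell$-separated diagonal because it is representable over $Y$.

Let $u\in R^*(Y,K)$ be homogeneous. We may assume it has even degree, since otherwise $u^\ell$ is zero or has even degree. The stack $Y_0$ is Deligne--Mumford with finite inertia. By the theorem of Illusie and Zheng recalled above, $q^*u^{\ell^{e_1}}=\rho_{Y_0,K}(v)$ for some $v\in H^*(Y_0,K)$. The two pullbacks of $v$ to $Y_1$ differ by an element of the kernel of $\rho_{Y_1,K}$, so the two pullbacks of some $v^{\ell^{e_2}}$ agree. By Lemma~\ref{lem:powers}, $v^{\ell^{e_2+2N}}=q^*w$ for some $w\in H^*(Y,K)$.

By \eqref{eq:closedpt} and Proposition~\ref{prop:cover}(i), the map $R^*(Y,K)\to R^*(Y_0,K)$ is injective. Hence $\rho_{Y,K}(w)=u^{\ell^{e_1+e_2+2N}}$. The integers $e_1$, $e_2$ and $N$ can be chosen independently of $u$, which proves (iii).

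\emph{The converse.}
Now suppose the diagonal is not $\ell$-separated. Take $g:S\to Y$ and $x:BE\to Y$ as in Lemma~\ref{lem:bad}, and consider the commutative ring $K=g_*\F_\ell$. Then $H^*(Y,K)=H^*(S,\F_\ell)$ is finite-dimensional and vanishes in degrees $\ge2$. On the other hand, $H^*(BE,\F_\ell)\to H^*(BE,x^*K)$ is injective.

The trivial square-zero extension $K\oplus x_*x^*K$ is a commutative ring on $Y$. Its cohomology is an extension of a finite-dimensional algebra by an infinite-dimensional square-zero ideal. Such an algebra is not finitely generated, so (ii) fails.

Finally, attach to each $\ell$-elementary point $[S'/E']\to Y$ the class $c_i(V_{E'})$. Morphisms of $\ell$-elementary points are representable, so by \eqref{eq:closedpt} these classes define an element $u_i\in R^{2i}(Y,K)$. For $E=\Z/\ell$, the total Chern class of $V_E$ is $(1-t^{\ell-1})^{\ell^{r-1}}$, where $t$ generates $H^2(BE,\F_\ell)$. So for $i=(\ell-1)\ell^{r-1}$, every power of $u_i$ is nonzero at $x$. No positive power of $u_i$ can then come from $H^*(Y,K)$, and (iii) fails. \qed

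\begin{exam}\label{ex:nonsep}
Let $G\to\A^1$ be the line with $\ell$ origins, viewed as an \'etale group scheme with fibre $\Z/\ell$ at $0$ and trivial fibres elsewhere. Its classifying stack $Y$ is a smooth Deligne--Mumford curve, stratified by $\mathbf G_m$ and $B(\Z/\ell)$. The Gysin map $H^{n-2}(B(\Z/\ell),\F_\ell)\to H^n(Y,\F_\ell)$ is bijective for $n\ge3$. The normal bundle of the closed stratum is trivial, so any product of two classes of degree $\ge3$ vanishes. Thus $H^*(Y,\F_\ell)$ is infinite-dimensional and its elements of positive degree are nilpotent, so it is not finitely generated. The map $\rho_{Y,\F_\ell}$ is not an $F$-isomorphism either, because the classes $c_{\ell-1}(V_{E'})$ define a non-nilpotent element of its target.
\end{exam}

\section{Smooth stacks}

The descent of powers in Lemma~\ref{lem:powers} is not available with $\Z_\ell$-coefficients. On a smooth stack we can use cycle classes instead.

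\subsection{Proof of Theorem~\ref{C}}

Let $\Lambda=\Z_\ell$. We may assume $Y$ connected. Let $f:X\to Y$ be proper and representable, with $X$ integral of dimension $\dim Y-c$. Since $Y$ is smooth, $f^!\Lambda[2c]$ is the dualizing complex of $X$ shifted by $-2\dim X$, and it lies in degrees $\ge0$. So the fundamental classes of the smooth charts of $X$ glue to a morphism $\Lambda\to f^!\Lambda[2c]$. This defines Gysin maps $H^i(X,\Lambda)\to H^{i+2c}(Y,\Lambda)$, compatible with restriction to open substacks of $Y$.

Since the stabilizers are affine, some dense open $\Sigma_0\subseteq Y$ carries a vector bundle $V$, of rank $n$ say, whose frame bundle is an algebraic space; see \cite[Prop.~3.5.9]{Kr} and \cite[Prop.~2.6]{HR}. Extend $V$ to a coherent sheaf on $Y$, and let $X$ be the closure of $\Sigma_0$ in the Grassmannian of its rank $n$ quotients. Pushing forward the Chern classes of the tautological bundle on $X$ gives classes $z_1,\dots,z_n$ on $Y$ with $z_i|_{\Sigma_0}=c_i(V)$.

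Complete $\Sigma_0$ to a stratification $\Sigma_0,\dots,\Sigma_m$ by smooth connected substacks such that each $Y_t=\Sigma_0\cup\dots\cup\Sigma_t$ is open. For $t\ge1$, let $z_{n+t}$ be the cycle class of the closure of $\Sigma_t$. It has positive degree. By Proposition~\ref{prop:koszul}, it suffices to prove that $K=\Kos(z_1,\dots,z_{n+m})$ is compact.

We show by induction on $t$ that $K|_{Y_t}$ is compact. The case $t=0$ is Lemma~\ref{lem:chern}. For $t\ge1$, let $i:\Sigma_t\to Y_t$ and $j:Y_{t-1}\to Y_t$ be the inclusions, and consider the exact triangle
\[
 i^!K\longrightarrow i^*K\longrightarrow i^*j_*j^*K .
\]
The last term is compact by the induction hypothesis and Corollary~\ref{cor:verdier}(iii). By purity and the dualizability of $K$, the first map is, up to shift, multiplication by $z_{n+t}$ on $i^*K$. So the cofibre of $z_{n+t}$ on $i^*K$ is compact, and hence so is the cofibre of $z_{n+t}^2$. Since $z_{n+t}^2$ kills $K$, the object $i^*K$ is a shift of a retract of the latter cofibre. Thus $K$ is compact on both $\Sigma_t$ and $Y_{t-1}$, and therefore on $Y_t$. \qed

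\subsection{Rational coefficients}

\begin{rem}\label{rem:rational}
For $\Lambda=\Q_\ell$, Corollary~\ref{cor:verdier} holds on every stack. The same proof therefore gives Theorem~\ref{C} with $\Q_\ell$-coefficients for every smooth stack with affine stabilizers.
\end{rem}

\begin{exam}\label{ex:node}
Let $S$ be the affine nodal cubic. Let $T\to S$ be the torus obtained from $\mathbf G_m^2\times\A^1$ by gluing the two fibres over the node along $\sigma=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The classifying stack $Y$ of $T$ over $S$ has affine diagonal.

The Leray spectral sequence identifies the even and odd parts of $H^*(Y,\Q_\ell)$ with the invariants and coinvariants of $\sigma$ on $\Q_\ell[a,b]$, where $\sigma a=a$ and $\sigma b=a+b$. These are $\Q_\ell[a]$ and $\Q_\ell[a,b]/(a)$. The odd part is thus an infinite-dimensional ideal annihilated by all classes of positive degree. So neither $H^*(Y,\Q_\ell)$ nor $H^*(Y,\Z_\ell)$ is finitely generated, although $H^*(Y,\F_\ell)$ is, by Theorem~\ref{A}.
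\end{exam}

\end{document}
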